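# The classifying space of the discrete cobordism category in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Atiyah's topological field theories are defined on a category whose morphisms are diffeomorphism classes of oriented cobordisms. Its classifying space has been computed in dimensions one and two. We determine its rational homotopy type in dimension three. The rational homotopy group in degree $4j$ has the dimension of the space of cusp forms of weight $2j$ for $SL_2(\mathbb Z)$. There is also one class in each degree $4j+2$, one class in degree $7$, and nothing else. This classifies the invertible field theories on Atiyah's category with rational coefficients.

## 1. Introduction

In Atiyah's axiomatisation [A], a $d$-dimensional topological field theory (TFT) is a symmetric monoidal functor on a discrete category. Its objects are closed oriented $(d-1)$-manifolds and its morphisms are diffeomorphism classes of cobordisms. An invertible theory, whatever its target, depends only on the classifying space of this category. If the diffeomorphisms are remembered one obtains instead a topological category $\mathcal C_d$, whose classifying space was identified by Galatius, Madsen, Tillmann and Weiss [GMTW]. The discrete category is the homotopy category $h\mathcal C_d$, and their method does not apply to it.

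In dimension two the problem was taken up by Tillmann [Ti] and by Juer and Tillmann [JT]. They computed the fundamental groups for several surface categories and classified the invertible theories with values in vector spaces. They also conjectured that the higher homotopy groups vanish. Steinebrunner [St2] showed that for $h\mathcal C_2$ this holds rationally but not integrally. He also computed $Bh\mathcal C_1$ [St1].

Dimension three is the setting of Chern–Simons theory and the quantum invariants. Here little seems to have been known beyond the lowest degrees, where one finds the signature anomaly. Juhász's presentation of $h\mathcal C_3$ [Ju] is intricate, and on this evidence it is suggested in [St2] that $Bh\mathcal C_3$ has no meaningful description. We show that rationally it has a simple one. Let $s_w$ be the dimension of the space of cusp forms of weight $w$ for $SL_2(\mathbb Z)$.

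**Theorem 1.1.** *We have*
$$\dim_{\mathbb Q}\ \pi_n(Bh\mathcal C_3)\otimes\mathbb Q=\begin{cases}s_{n/2}& n\equiv 0 \pmod 4,\\ 1& n\equiv 2\pmod 4\ \text{ or }\ n=7,\\ 0&\text{otherwise.}\end{cases}$$
*The map $B\mathcal C_3\to Bh\mathcal C_3$ is injective on rational homotopy groups. Its image consists of the classes in degrees $4j+2$.*

As $Bh\mathcal C_3$ is an infinite loop space, this determines its rational homotopy type. The first cusp form, of weight 12, appears in $\pi_{24}$. We do not determine the torsion.

Passing from $\mathcal C_3$ to $h\mathcal C_3$ collapses the moduli space of every three-manifold at once. Following the prime and JSJ decompositions, we show that almost all the effects of this cancel. What survives comes from the torus as an object and from the three-torus as a closed morphism. The last cancellation between these two depends on the non-vanishing of critical $L$-values.

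Several ideas come from earlier work. Deleting closed components, and filtering a cobordism category by complexity, are techniques of Steinebrunner [St1, St2, St3]. Section 3 rests on a theorem of Boyd, Bregman and Steinebrunner [BBS1] on sphere systems, and is a categorical form of their splitting map [BBS2]. The group $SO(4)$ appears there as it does in Hatcher's announced computation of the stable homology of $\mathrm{Diff}(\#^gS^1\times S^2)$, which we do not use. Section 5 is suggested by the F-structures of Cheeger and Gromov [CG].

**Outline and results:**

Besides $\mathcal C=\mathcal C_3$ we use the following categories.

- $\mathcal C'$, the *irreducible category*: cobordisms are irreducible, and composition is gluing followed by prime decomposition.
- $\mathcal A$, the *graph category*: the subcategory of tori and graph manifolds in $\mathcal C'$.
- $\mathcal S$, $\mathcal T$, $\mathcal F$, the *Seifert*, *torus* and *flag categories*: cobordisms are fibred by circles, by tori, or compatibly by both.

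In section 2 we set up the constructions and collect the results on three-manifolds that we need. In section 3 we construct $\mathcal C'$. In section 4 we show that the difference between $\mathcal C'$ and $h\mathcal C'$ is carried by $\mathcal A$. In section 5 we express $\mathcal A$ as an amalgam of $\mathcal S$ and $\mathcal T$ over $\mathcal F$, up to closed manifolds with virtually solvable fundamental group. These are treated in section 6. Section 7 contains the arithmetic and completes the proof. In section 8 we classify invertible TFTs. Appendix A contains the categorical statements used throughout.

## 2. Cobordism categories and the complex $[\mathcal X]$

### 2.1. Three constructions

Three-manifolds are smooth, compact and oriented, and their diffeomorphisms preserve orientation. Homology is rational, $C(Y)$ denotes the chains on a space $Y$, and all constructions with complexes are derived. Categories are symmetric monoidal ∞-categories, and functors between them are symmetric monoidal. A *module* over a category is an arbitrary functor from it, or from its opposite, to complexes. We write $\mathcal X(b)=\mathcal X(\emptyset,b)$. Thus $\mathcal C(M)$ is the union of the spaces $B\mathrm{Diff}_\partial(X)$ over the manifolds $X$ with boundary $M$.

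A category is *rigid* if every object has a dual. Its classifying space is then an infinite loop space. We write $[\mathcal X]$ for the rationalised spectrum, shifted so that
$$H_n[\mathcal X]=\pi_{n+1}(B\mathcal X)\otimes\mathbb Q.$$
A family of closed morphisms parametrised by $Y$ gives a map $C(Y)\to[\mathcal X]$.

For the cobordism category of $d$-manifolds with a tangential structure $Y\to BO(d)$, we have by [GMTW, Ng]
$$H_n[\mathcal X]=H_{n+d}(Y;\det),\qquad n\ge-1.\tag{2.1}$$
Cohomology classes evaluate on families by integration along the fibre. In particular $H_*[\mathcal C]$ has one class in each degree $4j+1$, detected by $\int p_1^{j+1}$.

Appendix A provides three constructions on a rigid category $\mathcal X$.

*Quotients.* A functor $\mathcal O\to\mathcal X$ has a quotient $\mathcal X/\!/\mathcal O$ with the same objects as $\mathcal X$, and
$$(\mathcal X/\!/\mathcal O)(b)=\operatorname{colim}_{a\in\mathcal O^{op}}\mathcal X(a,b).$$
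There is a cofibre sequence $[\mathcal O]\to[\mathcal X]\to[\mathcal X/\!/\mathcal O]$. If $\mathcal O$ is not rigid, $[\mathcal O]$ is formed from the group completion.

*Generators.* If a group $G$ acts on an object $a$, we can freely adjoin a $G$-invariant morphism $X\colon\emptyset\to a$. The result $\mathcal X\langle X\rangle$ satisfies
$$\mathcal X\langle X\rangle(b)=\coprod_n\mathcal X(a^{\sqcup n},b)_{h(G\wr\Sigma_n)}.$$
The cofibre of $[\mathcal X]\to[\mathcal X\langle X\rangle]$ is $C(BG)$. We call it the *cell* of $X$.

*Reduction.* Given a class of connected closed morphisms, $\bar{\mathcal X}$ is obtained by deleting all components in that class. If $Z(\mathcal X)$ denotes the chains on their moduli space, there is a cofibre sequence $Z(\mathcal X)\to[\mathcal X]\to[\bar{\mathcal X}]$.

### 2.2. String categories

Let a group $\hat G$ act on a closed connected orientable surface, and suppose that its orientation-preserving subgroup $G$ has index two. Let $\mathcal E_0$ be the cobordism category of surface bundles over $1$-manifolds, with structure group $\hat G$ and oriented total space. A *string category* is a category
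$$\mathcal E=\mathcal E_0\langle X_1,X_2,\dots\rangle,$$
where the $X_i$ are three-manifolds bounding the surface, with groups $G_i\to G$. Its morphisms are $1$-manifolds whose free end points are labelled by the $X_i$. The connected closed morphisms are circles and intervals $X_i\cup X_j$, and in $\bar{\mathcal E}$ we delete all of them. The other connected morphisms are cylinders and the $X_i$. We call these *elementary*.

**Lemma 2.1.** *If $G_1=G$, the summand of $Z(\mathcal E)$ consisting of intervals with an end $X_1$ maps by an equivalence to $[\mathcal E]$.*

*Proof.* By (2.1), $[\mathcal E_0\langle X_1\rangle]$ is the fibre of the projection
$$C(BG)=C(B\hat G)\oplus C(B\hat G;\det)\to C(B\hat G;\det).$$
The intervals $X_1\cup X_1$ have moduli space $B\hat G$ and map to $C(BG)$ by the transfer. This settles the case of one generator. For $i>1$ the intervals $X_1\cup X_i$ have moduli space $BG_i$ and map identically to the cell of $X_i$. ∎

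Let $\mathcal E^-\subset\bar{\mathcal E}$ consist of the morphisms all of whose components meet the source. Consider an $\bar{\mathcal E}$-module $F$ given by chains on moduli spaces of manifolds, on which morphisms act by gluing. Suppose that each manifold is the disjoint union of elementary components, parametrised as in $\bar{\mathcal E}$, and a remainder, which we call *stable*.

**Lemma 2.2.** *Let $\kappa$ be a function of the stable part, with values in a well-ordered set. Suppose that gluing a morphism of $\mathcal E^-$ to a stable manifold either lowers $\kappa$, or preserves both $\kappa$ and stability. Then $\kappa$ filters $F$ by submodules, and*
$$\mathrm{gr}_tF\simeq\bar{\mathcal E}\otimes_{\mathcal E^-}F_t,$$
*where $F_t\subset\mathrm{gr}_tF$ is spanned by the stable manifolds.*

*Proof.* Every morphism of $\bar{\mathcal E}$ factors, with a contractible space of choices, as a morphism of $\mathcal E^-$ followed by the addition of disjoint elementary components. So no morphism raises $\kappa$. For the same reason $\bar{\mathcal E}$ is free over $\mathcal E^-$ on these additions, so induction adds elementary components and does nothing else. ∎

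### 2.3. Results on three-manifolds

We use geometrisation, the classification of Seifert fibrations [Or, Sc], and the following theorems.

**(M1)** We have $\mathrm{Diff}_\partial(B^3)\simeq *$. The group $\mathrm{Diff}(S^1\times S^2)$ is equivalent to the automorphism group of the sphere bundle $S^1\times S^2\to S^1$ [Ha2, Ha3]. If $N$ is spherical, or hyperbolic of finite volume, then $\mathrm{Diff}(N)\simeq\mathrm{Isom}^+(N)$ [BK, Ga, Ha1, HKMR].

**(M2)** An irreducible manifold has a minimal system of incompressible tori cutting it into atoroidal and Seifert pieces, and this system is unique up to isotopy [Ha5]. Unless the manifold is a torus bundle, the space of such systems is contractible. For a Haken manifold, the spaces of diffeomorphisms and of homotopy equivalences relative to the boundary are equivalent [Wa, Ha1, Ha4, Iv].

**(M3)** For an aspherical Seifert manifold, the group of fibre-preserving diffeomorphisms is equivalent to the group of diffeomorphisms preserving the fibre subgroup of $\pi_1$ and the fibre slopes on the boundary [HKMR, MS, BK]. If the base orbifold is hyperbolic, this is all of $\mathrm{Diff}$ and the fibration is unique up to isotopy.

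**(M4)** Let $X\ne S^1\times S^2$ be connected and reducible, with no boundary spheres. Then the topological poset of non-empty systems of essential, pairwise non-parallel spheres in $X$ is contractible.

In [BBS1, §3], (M4) is proved for the subposet of systems that cut $X$ into punctured irreducible manifolds, and boundary spheres are allowed there. Our version follows by Quillen's Theorem A. Indeed, consider the systems of that kind which contain a given system $\sigma$. On discarding the spheres that bound punctured balls in $X\setminus\sigma$, they retract onto a product of the posets of [BBS1], one for each piece.

## 3. The irreducible category

**Theorem 3.1.** *There is an essentially surjective functor $\mathcal C\to\mathcal C'$ of rigid categories with the following properties.*

*(a) The ball is an isomorphism $\emptyset\to S^2$ in $\mathcal C'$. If $M$ has no sphere components, then $\coprod_XB\mathrm{Diff}_\partial(X)\to\mathcal C'(M)$ is a homology equivalence, where $X$ runs through the irreducible manifolds with boundary $M$ and no component $S^3$. Acyclic components of $\mathcal C'(M)$ are contractible. Any manifold is sent to the component of the disjoint union of its irreducible summands.*

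*(b) The fibre of $[\mathcal C]\to[\mathcal C']$ is $C(BSO(4))$, and the fibre of $[h\mathcal C]\to[h\mathcal C']$ is $\mathbb Q$. Both are generated by the closed morphism $S^3$.*

*Proof.* *Step 1: Construction.* Let $\mathcal D=\mathcal D_0\langle B^3\rangle$ be the string category of sphere bundles, with $\hat G=O(3)$ and $G_1=SO(3)$. Reduce $\mathcal C$ by deleting $S^3$ and $S^1\times S^2$. Let $\mathcal C'$ be obtained from $\bar{\mathcal C}/\!/\bar{\mathcal D}$ by applying Bousfield's $H\mathbb Q$-localisation to the morphism spaces. This localisation preserves products and homology, and it makes acyclic spaces contractible.

In $\mathcal C'$ the morphisms $S^2\times I$ and $B^3\sqcup B^3$ agree. This gives the first and last claims in (a).

The fibre of $[\mathcal C]\to[\mathcal C']$ is the pushout of $[\mathcal D]\leftarrow Z(\mathcal D)\to Z(\mathcal C)$. The intervals cancel $[\mathcal D]$ by Lemma 2.1, and the circles cancel the summand of $S^1\times S^2$ by (M1). This leaves $C(BSO(4))$.

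*Step 2: A filtration.* By duality, $C\mathcal C'(M)$ is the colimit of the $\bar{\mathcal D}$-module $F(a)=C\bar{\mathcal C}(a\sqcup M)$. By (M1) the balls and cylinders in $\bar{\mathcal C}$ are parametrised as in $\bar{\mathcal D}$.

Consider a stable component with $n$ boundary spheres. Suppose that after capping these it has $g$ summands $S^1\times S^2$ and $r$ irreducible summands other than $S^3$. Put $\kappa=2g+2r+n-2\ge0$, and sum over the stable components. Gluing two spheres preserves $\kappa$ and stability, and attaching a ball lowers $\kappa$. By Lemma 2.2, the colimit of $\mathrm{gr}_tF$ is the colimit of $F_t$ over $\mathcal D^-$.

The module $F_0$ is concentrated at the object $\emptyset$, where it is the chains on the moduli space of irreducible manifolds. As $\emptyset$ has no outgoing morphisms in $\mathcal D^-$ other than the identity, this is also its colimit.

*Step 3: The layers with $t>0$ have zero colimit.* Let $\mathcal D^\circ\subset\mathcal D^-$ consist of the morphisms containing no ball. Then $F_t$ is the extension by zero of a $\mathcal D^\circ$-module. Consider the colimit-preserving functor which sends a $\mathcal D^\circ$-module $L$ to the colimit of its extension by zero.

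If $L$ is corepresented by $a$, its extension by zero is the total cofibre of the cube $I\mapsto C\mathcal D^-(a\setminus I,-)$. Here $I$ runs through the sets of components of $a$, and the maps fill in balls. Every vertex has colimit $\mathbb Q$, so the result is zero unless $a=\emptyset$. The functor is therefore
$$L\longmapsto\operatorname{cofibre}\Big(\operatorname{colim}_{a\to\emptyset,\ a\ne\emptyset}L(a)\to L(\emptyset)\Big),$$
since this has the same values on corepresentable modules.

For $L=F_t$, the colimit in this formula parametrises manifolds $X$ with boundary $M$ and $\kappa(X)=t$, together with a non-empty system of spheres cutting $X$ into stable pieces. Such spheres are exactly the essential, pairwise non-parallel ones. Since $t>0$, some component of $X$ is reducible, and it is not $S^1\times S^2$. The cofibre vanishes by (M4). This proves (a).

*Step 4: The discrete category.* There is a functor $h\mathcal C_2\to h\mathcal C$ sending a surface of genus $g$ with $n$ boundary circles to $\#^gS^1\times S^2$ with $n$ balls removed. It becomes trivial in $h\mathcal C'$.

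By uniqueness of prime decompositions, $h\mathcal C(-,M)$ is a disjoint union, over the irreducible $X$ in (a), of functors
$$h\mathcal C_2(-,\pi_0X\times S^1)/\mathfrak S_X .$$
Here the finite group $\mathfrak S_X$ permutes diffeomorphic closed components. Each of these functors has acyclic homotopy colimit. Hence $h\mathcal C/\!/h\mathcal C_2\to h\mathcal C'$ is a homology equivalence on morphism spaces. Finally $[h\mathcal C_2]\simeq\mathbb Q$, generated by the sphere [St2, Ti]. ∎

## 4. Reduction to graph manifolds

### 4.1. A complexity

Let $V$ be the solid torus and $K$ the orientable twisted interval bundle over the Klein bottle. For a manifold $Y$ whose boundary consists of tori put
$$c(Y)=(\|Y\|,\kappa(Y)),$$
ordered lexicographically. Here $\|Y\|$ is the simplicial volume. From now on $\kappa(Y)$ is the sum of $-\chi$ over the hyperbolic base orbifolds of the Seifert pieces of the irreducible summands of $Y$.

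**Lemma 4.1.** *The values of $c$ form a well-ordered set, and $c$ is additive under connected sum and under gluing along incompressible tori. Dehn filling does not raise $c$. It lowers $c$ unless the summand containing the filled torus is $T^2\times I$, $V$ or $K$.*

*Proof.* Hyperbolic volumes are well-ordered [Th, §6.6]. So are the numbers $n+\sum(1-1/p_i)$ with $n\ge-2$, and hence so are finite sums of positive numbers of either kind. Additivity of $\|\cdot\|$ is in [So]. Additivity of $\kappa$ follows from that of $\chi$.

We prove the last two statements by induction on $c(Y)$. A compressible boundary torus lies in a solid torus summand. So the inductive hypothesis implies that gluing tori does not raise $c$, for manifolds of complexity below $c(Y)$.

Fillings of the three exceptional manifolds have $c=0$. Otherwise the filled torus lies in a piece $S$ that is hyperbolic or has hyperbolic base. We claim that $c(S(\alpha))<c(S)$.

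If $S$ is hyperbolic, $S(\alpha)$ underlies the orbifold filling $S(n\alpha)$. For large $n$ this orbifold is hyperbolic of smaller volume [Th, §§5.8, 6.5]. A finite manifold cover of it maps to $S(\alpha)$, and so $\|S(\alpha)\|<\|S\|$.

If $S$ is Seifert, then $S(\alpha)$ is either Seifert with base of larger Euler characteristic, or a connected sum of solid tori, lens spaces and copies of $S^1\times S^2$.

Now cut $Y$ into its pieces, fill $S$, and reglue. ∎

Irreducible manifolds with $\|Y\|=0$ are called *graph manifolds*. By Lemma 4.1, tori and graph manifolds form a rigid subcategory $\mathcal A\subset\mathcal C'$.

### 4.2. Cores

Fix a surface $M$ whose components have genus at least two. A *core* is an irreducible manifold $P$ with boundary $M\sqcup a_P$, where $a_P$ is a union of tori, whose components are atoroidal and not Seifert. An irreducible manifold bounded by $M$ and tori has a core, namely the union of its non-Seifert pieces. Write $P'\prec P$ if $P'$ is the core of the union of the irreducible summands of a filling of one torus of $P$.

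**Lemma 4.2.** *(a) The relation $\prec$ has no infinite descending chains.*

*(b) The group $\mathrm{Diff}(P\ \mathrm{rel}\ M)$ is homotopy equivalent to a finite group.*

*Proof.* (a) Let $d$ denote doubling along $M$. Let $X$ be a filling of a torus $T$ of $P$, and let $P'$ be the resulting core. By Lemma 4.1,
$$c(dP')\le c(dX)\le c(dP).$$
It suffices to show that if $c(dX)=c(dP)$, then $P'$ has fewer boundary tori than $P$.

Cut $P$ along a maximal family of compressing discs for $M$, and let $P_1$ be the piece containing $T$. The summand of $dP$ containing $T$ is exceptional, so $P_1$ is not a hyperbolic component disjoint from $M$. That summand is therefore the double of $P_1$, and it has at least two boundary tori. Hence it is $T^2\times I$, and so is $P_1$.

Thus $X$ is obtained by replacing $P_1$ with a solid torus and reattaching the $1$-handles. It is irreducible. It is also atoroidal, because an incompressible torus can be moved off the discs into one of the other pieces. So $P'=X$.

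(b) Components disjoint from $M$ are covered by (M1). A component meeting $M$ has a geometrically finite hyperbolic structure whose conformal boundary lies in $M$ and whose cusps are the tori. By Marden's isomorphism theorem [Ma], a diffeomorphism fixing the conformal boundary pointwise is homotopic to the identity. The image of the fundamental group of each component of $M$ has trivial centraliser, and the cusp subgroups are malnormal. So the space of homotopy equivalences of pairs relative to $M$ is contractible. By (M2), so is the diffeomorphism group. ∎

**Theorem 4.3.** *The functor $\mathcal C'\amalg_{\mathcal A}h\mathcal A\to h\mathcal C'$ is a homology equivalence on morphism spaces.*

*Proof.* Every object of $\mathcal C'$ is isomorphic to a union of tori and a surface $M$ as above. Put $F=C\mathcal C'(-,M)$ and $F^\flat=\mathbb Q[h\mathcal C'(-,M)]$, regarded as modules over $\mathcal A$ and $h\mathcal A$. By Corollary A.2 and duality, we must show that $F\otimes_{\mathcal A}h\mathcal A\to F^\flat$ is an equivalence.

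*Step 1: A filtration.* Choose a well-ordering of the cores that extends $\prec$. A manifold with core $P$ is a composite $P\circ Y$, where $Y\in\mathcal A(a,a_P)$ has no solid torus attached to $a_P$. Conversely, every such composite is irreducible with core $P$.

If $Y$ does have a solid torus attached to $a_P$, then $P\circ Y=P'\circ Y'$ with $P'\prec P$. By induction its core precedes $P$. So $F$ and $F^\flat$ are filtered by submodules indexed by the cores.

*Step 2: The layers.* Let $L$ be the quotient of $C\mathcal A(-,a_P)$ by the submodule of those $Y$ with a solid torus attached to $a_P$. By (M2), the layer of $F$ at $P$ is the homotopy orbits of $L$ under $\mathrm{Diff}(P\ \mathrm{rel}\ M)$.

The space of solid tori bounding a given torus is the discrete set of slopes. Hence $L$ is the total cofibre of the cube
$$I\longmapsto\bigoplus_{\text{slopes on }I}C\mathcal A(-,a_P\setminus I),$$
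where $I$ runs through the sets of components of $a_P$.

Tensoring with $h\mathcal A$ replaces each representable module by the corresponding one for $h\mathcal A$. It therefore turns $L$ into its discrete analogue. By Lemma 4.2(b) the homotopy orbits are then coinvariants under a finite group, and these form the layer of $F^\flat$ at $P$. ∎

## 5. The graph category

### 5.1. The categories $\mathcal T$, $\mathcal F$ and $\mathcal S$

Let $\Lambda\subset GL_2(\mathbb Z)$ be the group of upper triangular matrices. Let $\mathcal T_0$ and $\mathcal F_0$ be the categories of torus bundles over $1$-manifolds with structure groups $T^2\rtimes GL_2(\mathbb Z)$ and $T^2\rtimes\Lambda$. In $\mathcal F_0$ the tori carry an invariant slope, the *fibre slope*. Define string categories
$$\mathcal T=\mathcal T_0\langle V,K\rangle,\qquad \mathcal F=\mathcal F_0\langle W,V_s,K_1,K_2\rangle .$$
The generators of $\mathcal F$ are as follows.

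- The *window* $W$ is the solid torus whose fibre slope is the meridian.
- The $V_s$ are the solid tori with any other slope, up to diffeomorphism. The slope extends to a Seifert fibration whose core has multiplicity $p(s)\ge1$. We write $V_1$ for the one with $p(s)=1$.
- The manifolds $K_1$ and $K_2$ are $K$ with the slopes of its two Seifert fibrations, over the Möbius band and over $D^2(2,2)$ respectively.

The group of each generator is its diffeomorphism group, preserving the slope where there is one. The group of $W$, which is also that of $V$, is $T^2\rtimes(\Lambda\cap SL_2(\mathbb Z))$. So Lemma 2.1 applies to $W$.

Let $\mathcal S_0$ be the cobordism category of circle bundles, with oriented total space, over possibly non-orientable surfaces. Let $\mathcal O\subset\mathcal S_0$ consist of the morphisms all of whose components meet the source. Put
$$\mathcal S_w=\mathcal S_0/\!/\mathcal O,\qquad\mathcal S=\mathcal S_w\langle V_s:p(s)\ge2\rangle.$$

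A morphism $a\to b$ of $\mathcal S_0$ factors, with a contractible space of choices, as a morphism of $\mathcal O$ followed by the addition of the components that miss $a$. Therefore
$$\mathcal S_w(b)\simeq\coprod_{I}\mathcal S_0(b\setminus I),$$
where $I$ runs through the sets of components of $b$. We regard the tori in $I$ as bounding windows. Gluing a window to a connected circle bundle destroys it and leaves windows on its other boundary tori. The connected morphisms of $\mathcal S$ are thus Seifert fibrations, windows, and the closed manifolds $V_s\cup W$ with $p(s)\ge 2$.

The same rule holds in $\mathcal C'$. A connected circle bundle with a window attached is a connected sum of windows and copies of $S^1\times S^2$. The component of $\mathcal C'(b)$ containing a union of windows is contractible. So by Corollary A.2(b) the total space functor $\mathcal S_0\to\mathcal C'$ extends uniquely to $\mathcal S_w$, with windows going to windows.

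Using (M3) for the generators, we obtain a commutative square
$$\begin{array}{ccc}\mathcal F&\longrightarrow&\mathcal S\\ \downarrow&&\downarrow\\ \mathcal T&\longrightarrow&\mathcal A.\end{array}\tag{5.1}$$
The functors from $\mathcal T$ and $\mathcal S_0$ to $\mathcal C'$ come with lifts to $\mathcal C$, and these agree on $\mathcal F_0$.

The square maps to a *discrete counterpart*. Put $\mathcal A^\flat=h\mathcal A$ and $\mathcal S^\flat=h\mathcal S$. Define the string categories $\mathcal T^\flat$ and $\mathcal F^\flat$ by replacing every group with its image in $GL_2(\mathbb Z)$. They have the same homotopy categories as $\mathcal T$ and $\mathcal F$, and their reductions are discrete.

**Lemma 5.1.** *We have $[\mathcal S_w]\simeq0\simeq[h\mathcal S_w]$. Consequently the closed manifolds $V_s\cup W$ with $p(s)\ge2$ map by an equivalence to $[\mathcal S]$, and likewise to $[h\mathcal S]$.*

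*Proof.* The map $B\mathcal O\to B\mathcal S_0$ is an equivalence by [GMTW, Theorem 6.1]. So $[\mathcal S_w]\simeq0$.

For $h\mathcal S_w$, let $T$ be the fibred torus. Let $J_n(b)$ be the vector space spanned by the morphisms $T^{\sqcup n}\to b$, modulo those in which some source torus bounds a window, and modulo the action of $\{\pm1\}^n$. The endomorphism $W\circ W^\vee$ of $T$ is idempotent, so $J_n$ is a direct summand of a corepresentable module. It is projective, and its colimit is zero for $n>0$. Filling a source torus with $V_1-W$ defines face maps, and hence a complex
$$\cdots\to J_1\to J_0\to\mathbb Q\to0,$$
where $\mathbb Q$ is the constant module.

Filter this complex by the number of components that are not windows. Filling with $W$ lowers this number. Filling all source tori with $V_1$ identifies a basis element of $J_n(b)$ with a manifold $X$ and a map from $\{1,\dots,n\}$ to its set of non-window components, up to permuting isomorphic closed components. So the associated graded complex of $J_\bullet$ is a sum of coinvariants, under finite groups, of augmented chain complexes of simplices. These are acyclic unless $X$ consists of windows only.

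Hence $J_\bullet$ is a projective resolution of $\mathbb Q$. Its colimit is $\mathbb Q$ in degree zero, so $Bh\mathcal S_w$ is acyclic.

It follows that $[\mathcal S]$ is the sum of the cells of the $V_s$, and $V_s\cup W$ maps identically to the cell of $V_s$. The same argument applies to $h\mathcal S$. Indeed, adjoining the $V_s$ to $h\mathcal S_w$ with the group $\{\pm1\}$ gives a category with homotopy category $h\mathcal S$, whose morphism spaces are groupoids with finite automorphism groups. ∎

### 5.2. An amalgam

We reduce $\mathcal A$ and $\mathcal S$ by deleting the connected closed morphisms with $\kappa=0$. In $\mathcal A$ these are the spherical, flat, Nil and Sol manifolds. The functors in (5.1) respect the reductions.

**Theorem 5.2.** *The functor $\bar{\mathcal S}\amalg_{\bar{\mathcal F}}\bar{\mathcal T}\to\bar{\mathcal A}$ is a homology equivalence on morphism spaces. So is its discrete counterpart.*

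*Proof.* By Corollary A.2 we must show that
$$\bar{\mathcal T}\otimes_{\bar{\mathcal F}}C\bar{\mathcal S}(-)\to C\bar{\mathcal A}(-)$$
is an equivalence.

*Step 1: A filtration.* In both $\bar{\mathcal S}$ and $\bar{\mathcal A}$, the components with $\kappa=0$ are exactly the elementary ones. By Lemma 4.1, gluing cylinders or copies of $K$ to a stable manifold preserves $\kappa$ and stability, while attaching a solid torus lowers $\kappa$. So Lemma 2.2 applies to both modules. Let $S_t$ and $A_t$ be the resulting modules of stable manifolds. It suffices to show that $\mathcal T^-\otimes_{\mathcal F^-}S_t\to A_t$ is an equivalence.

*Step 2: The layers.* Let $a$ be an object of $\mathcal F$, and consider a morphism $a\to b$ of $\mathcal T^-$. Call a component *matched* if it misses $b$ and comes from $\mathcal F$. The matched components are the solid tori, the cylinders joining two tori of $a$ with equal fibre slopes, and the copies of $K$ attached along one of their two fibre slopes.

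Let $\mathcal M(a,b)$ be the space of morphisms with no matched component. Splitting off the matched components shows that $\mathcal T^-(-,b)$ is free over $\mathcal F^-$ on these. Hence
$$(\mathcal T^-\otimes_{\mathcal F^-}S_t)(b)\simeq\bigoplus_a\big(C\mathcal M(a,b)\otimes S_t(a)\big)_{h\mathrm{Aut}(a)}.$$

The right-hand side parametrises Seifert manifolds with hyperbolic bases, glued to each other and to copies of $K$ so that fibres never match. This is exactly the JSJ decomposition of a stable graph manifold. By (M2) and (M3) the map to $A_t(b)$ is an equivalence.

*Step 3: The discrete case.* The same formula now gives the chains on the homotopy orbits of a set. By uniqueness of the JSJ decomposition, the orbits are the diffeomorphism classes of stable graph manifolds. Up to a finite permutation, an element of a stabiliser is trivial on the tori that pass through to $b$, and it preserves two distinct slopes on every other torus. So the stabilisers are finite. ∎

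## 6. Closed manifolds with virtually solvable fundamental group

Let $\mathbb G$ be the pullback of $[\mathcal A]\to[\mathcal C']\leftarrow[\mathcal C]$. By Theorem 3.1 it is an extension of $[\mathcal A]$ by $C(BSO(4))$.

Each complex $X$ in this section maps to a discrete counterpart $X^\flat$, built in the same way from $h\mathcal C$, $h\mathcal C'$ and the discrete square. We write $X^\circ$ for the fibre of $X\to X^\flat$. By Theorem 4.3,
$$E:=\operatorname{fibre}\big([\mathcal C]\to[h\mathcal C]\big)\simeq\mathbb G^\circ .$$

By Theorem 5.2, $[\mathcal A]$ is the total complex of the punctured cube
$$Z(\mathcal F)\to[\mathcal F]\oplus Z(\mathcal S)\oplus Z(\mathcal T)\to[\mathcal S]\oplus[\mathcal T]\oplus Z(\mathcal A).\tag{6.1}$$
Each $Z$ is a direct sum over isomorphism classes of connected closed manifolds with the structure in question.

### 6.1. Solid tori and lens spaces

Lens spaces will exclude $S^3$ and $S^1\times S^2$. We form a subdiagram of (6.1). Keep $[\mathcal S]$ and $[\mathcal T]$, and replace $\mathcal F$ by the category $\mathcal F'$ without the generator $K_1$. In the four complexes $Z$ keep only the following summands.

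- $Z_0(\mathcal F)$: the intervals in $\mathcal F'$ with an end $W$.
- $Z_0(\mathcal S)$: the manifolds $V_s\cup W$.
- $Z_0(\mathcal T)$: all intervals $V\cup V$, and the interval $K\cup V$ underlying $K_2\cup W$, which is $\mathbb{RP}^3\#\mathbb{RP}^3$.
- $Z_0(\mathcal A)$: the lens spaces.

Let $\mathbb G_0\to\mathbb G$ be the pullback of the total complex of this subdiagram. It receives compatible maps from $[\mathcal F_0]$, $[\mathcal T_0]$ and $[\mathcal S_0]$.

**Proposition 6.1.** *There is a cofibre sequence $[\mathcal F_0]\to[\mathcal T_0]\to\mathbb G_0$, compatible with its discrete counterpart. The homology of $\mathbb G_0^\circ$ is concentrated in the degrees $4j$ with $j\ge1$. There it agrees with that of $\mathbb G_0$ and has dimension $s_{2j+2}$.*

*Proof.* *Step 1: Windows.* By Lemmas 2.1 and 5.1, the maps $Z_0(\mathcal F)\to[\mathcal F']$ and $Z_0(\mathcal S)\to[\mathcal S]$ are equivalences. So $\mathbb G_0$ is the pushout of
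$$[\mathcal T]\leftarrow Z_0(\mathcal T)\to L,$$
where $L$ is an extension of $Z_0(\mathcal A)$ by $C(BSO(4))$. Write $Z_0(\mathcal T)=Z_L\oplus Z_W\oplus Z_K$. Here $Z_W$ belongs to $S^1\times S^2$, $Z_K$ belongs to $K\cup V$, and $Z_L$ belongs to $S^3$ and the lens spaces.

*Step 2: The map $Z_L\to L$ is an equivalence.* The sphere $S^3$ and each lens space $N$ have exactly one decomposition $V\cup V$ up to diffeomorphism. Its automorphism group is equivalent to the group of isometries preserving the Clifford torus. This is the normaliser of a maximal torus in $\mathrm{Isom}^+(N)$, and so its classifying space has the rational homology of $B\mathrm{Diff}(N)$. The Weyl group contains $-1$, so this homology lies in degrees divisible by four. In the discrete counterpart all the groups are finite.

*Step 3: The map $Z_W\to L$ is null.* It lands in $C(BSO(4))$. The complex $Z_W$ is $C(B(T^2\rtimes\Lambda))$. Its homology lies in degrees divisible by four, and is carried by the circle that rotates the first factor of $S^1\times S^2$.

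This family comes from the functor $-\times S^2\colon\mathcal C_1\to\mathcal D$. Its map to the fibre of $[\mathcal C]\to[\mathcal C']$ therefore factors through $[\mathcal C_1]$, which is concentrated in degree $-1$.

In the discrete counterpart, $S^1\times S^2$ corresponds to the torus in $h\mathcal C_2$, which has Euler characteristic zero. For degree reasons the two null-homotopies are compatible.

*Step 4: Cancellation.* It follows that $\mathbb G_0$ is the cofibre of a map $Z_W\oplus Z_K\to[\mathcal T]$. On $Z_W$ this is the natural map. On $Z_K$ it differs from the natural map by one that factors through $Z_L$, and hence through $[\mathcal T_0\langle V\rangle]$. So $Z_K$ cancels the cell of $K$.

By Lemma 2.1, what is left is the cofibre of $[\mathcal F_0\langle W\rangle]\to[\mathcal T_0\langle V\rangle]$. The cells of $W$ and $V$ agree, and we obtain the cofibre sequence.

By (2.1) it gives
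$$H_n(\mathbb G_0)=\bigoplus_{k\ge0}H_{n+1-2k}\big(GL_2(\mathbb Z),\Lambda;\mathrm{Sym}^k\otimes\det\big).$$
The term $k=0$ is $H_n(\mathbb G_0^\flat)$, and is non-zero only for $n=1$. The terms with $k$ odd vanish. For even $k>0$ the Eichler–Shimura isomorphism gives only an $H_1$, of dimension $s_{k+2}$. ∎

### 6.2. The remaining manifolds

Let $\Gamma=SL_3(\mathbb Z)$, and let $D=T^3\rtimes\Gamma\simeq\mathrm{Diff}(T^3)$. Let $\Gamma_1$, $\Gamma_2$ and $\Gamma_0$ be the stabilisers of a line, a plane containing it, and the flag they form. Put $D_i=T^3\rtimes\Gamma_i$. These are the automorphism groups of $T^3$ as a morphism of $\mathcal S$, $\mathcal T$ and $\mathcal F$ respectively. Their discrete counterparts are
$$D_1^\flat=1,\qquad D_2^\flat=S^1\rtimes GL_2(\mathbb Z),\qquad D_0^\flat=S^1\rtimes\Lambda,$$
where $S^1$ rotates the base circle. Let $\partial$ be the homotopy pushout $BD_1\cup_{BD_0}BD_2$, and define $\partial^\flat$ likewise.

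Let $\mathbb G_1$ be obtained from $\mathbb G_0$ by including all the summands of (6.1) with underlying manifold $T^3$. Then
$$\mathbb G_1/\mathbb G_0=C(BD,\partial),\qquad(\mathbb G_1/\mathbb G_0)^\flat=C(*,\partial^\flat).$$

**Proposition 6.2.** *The map $\mathbb G_1^\circ\to\mathbb G^\circ$ is an equivalence.*

*Proof.* *Step 1: The quotient.* The quotient $\mathbb G/\mathbb G_1$ consists of the remaining summands of the four complexes $Z$, together with the cell of $K_1$. Call the summands of $Z(\mathcal F)$ *edges*, and those of $Z(\mathcal S)$ and $Z(\mathcal T)$ *vertices*.

All maps preserve the underlying manifold $N$, except for the maps to the cell of $K_1$. So that cell and the summands with $N=S^1\times S^2$ form a subcomplex, and the quotient by this subcomplex is a direct sum over the other $N$. We treat each $N$ separately, counting the cell of $K_1$ as a vertex for $S^1\times S^2$.

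Call a vertex a *leaf* if exactly one edge maps to it, and this map is an equivalence, also in the discrete counterpart. A leaf and its edge may be removed.

*Step 2: Manifolds that are not aspherical.* We remove the following leaves in turn.

1. The cell of $K_1$, with the edge $K_1\cup W$. Also the Seifert fibrations over $\mathbb{RP}^2(p)$, with the edges $K_1\cup V_s$.
2. The vertices $K\cup V$, with the edges $K_2\cup V_s$.
3. The Seifert fibrations over $S^2(p,q)$, with the edges $V_s\cup V_{s'}$.

Here $p,q\ge1$. For the Seifert fibrations in 1 and 3, the fibre of the map from the edge to the vertex is the space of circles that split the base in the stated way. This space is contractible if there is a cone point, and is equivalent to $\mathbb{RP}^2$ otherwise. In the discrete counterpart the groups are finite. A vertex $K\cup V$ has exactly two edges, one for each fibration of $K$, and both have the same automorphism group as the vertex. The first of them is removed in 1.

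If $N$ is reducible, $S^3$ or a lens space, nothing remains. Otherwise $N$ is spherical with non-cyclic fundamental group. What remains is its unique fibration over an orbifold $S^2(p,q,r)$, mapping to $C(B\mathrm{Diff}(N))$.

The automorphism group of this fibration is a finite extension of the circle action, and it contains an element reversing the fibres. By (M1), $\mathrm{Diff}(N)$ is a finite extension of $S^1$ or $SO(3)$ with that circle as a maximal torus. So both classifying spaces have the rational homology of $BO(2)$, and the map is an equivalence. In the discrete counterpart both terms are $\mathbb Q$.

*Step 3: Aspherical manifolds.* If $N$ is a Sol manifold or the Hantzsche–Wendt manifold, all the groups involved are finite up to homotopy. So every summand $X$ has $X^\circ=0$.

If $N$ is a Nil manifold, it has a unique Seifert fibration, whose automorphism group is $\mathrm{Diff}(N)$ by (M3). Each of its structures in $\mathcal T$ has a unique invariant slope, and so is a leaf.

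It remains to consider the flat manifolds with holonomy of order $2$, $3$, $4$ or $6$. Each is a torus bundle in one way, and the monodromy does not have eigenvalue $1$. The group of vertical translations is therefore finite up to homotopy. So this vertex, and any edge mapping to it, has $X^\circ=0$ and may be discarded.

For holonomy of order $2$ there are two further vertices. The fibration over the Klein bottle is now a leaf with edge $K_1\cup K_1$. After it is removed, $K\cup K$ is a leaf with edge $K_2\cup K_2$.

In each case only the Seifert fibration along the axis of the holonomy remains. Its automorphism group is $\mathrm{Diff}(N)$ by (M3). ∎

## 7. The three-torus and cusp forms

### 7.1. Dimensions

Let $\mathrm{Pol}_k$ be the space of homogeneous polynomials of degree $k$ on $\mathbb Q^3$. Multiplication by integers on $T^3$ splits the homology of $BD$, $BD_i$ and $\partial$ into *weights*. The weight $k$ part of $H_n(BD)$ is $H_{n-2k}(\Gamma;\mathrm{Pol}_k^*)$.

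The space $B\Gamma_1\cup_{B\Gamma_0}B\Gamma_2$ is a model for the Borel–Serre boundary. So by Poincaré duality, the weight $k$ part of $H_n(BD,\partial)$ is $H^{5+2k-n}(\Gamma;\mathrm{Pol}_k^*)$.

By [BHHM, §6], the non-zero cohomology groups of $\Gamma$ with coefficients in $\mathrm{Pol}_k$, or in its dual, are as follows. The last column gives the corresponding degree in $H_*(BD,\partial)$. Throughout, $j\ge1$.

| weight $k$ | group | dimension | degree $n$ |
|---|---|---|---|
| $0$ | $H^0$ | $1$ | $5$ |
| $2j$ | $H^3$ | $s_{2j+2}$ | $4j+2$ |
| $2j-1$ | $H^2$ | $s_{2j+2}+1$ | $4j+1$ |

We also have
$$\tilde H_n(\partial^\flat)=\bigoplus_kH_{n-2k}(GL_2(\mathbb Z),\Lambda;\det{}^k).$$
This is one-dimensional for $n=4j$ and zero otherwise.

Let $E'$ be the fibre of $E\to C(BD,\partial)$. By Propositions 6.1 and 6.2, its homology is concentrated in the degrees $4j$, and there is an exact sequence
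$$0\to H_{4j}(\mathbb G_0)\to H_{4j}(E')\to\tilde H_{4j}(\partial^\flat)\to0.\tag{7.1}$$
The middle term has dimension $s_{2j+2}+1$.

Together with the table, this already proves that all the groups in Theorem 1.1 are finite-dimensional, and it determines those in degrees $0$ and $1$ modulo four. For the others we need the connecting map
$$\delta\colon H_{4j+1}(BD,\partial)\to H_{4j}(E').$$

### 7.2. Eisenstein series

Let $U_i\cong\mathbb Z^2$ be the unipotent radical of $\Gamma_i$ for $i=1,2$, so that $\Gamma_i/U_i=GL_2(\mathbb Z)$. Up to twists by the determinant, the groups $H^q(U_1;\mathrm{Pol}_k)$ for $q=0,1,2$ are $\mathrm{Sym}^k$, $\mathrm{Sym}^{k+1}$ and $\mathbb Q$. In particular $H^1(\Gamma_1;\mathrm{Pol}_k)=0$ for odd $k$.

**Lemma 7.1.** *For odd $k$, the restriction $H^2(\Gamma;\mathrm{Pol}_k)\to H^2(\Gamma_1;\mathrm{Pol}_k)$ is injective.*

*Proof.* The source has dimension $s_{k+3}+1$. The target contains a cuspidal subspace of dimension $s_{k+3}$ inside $H^1(GL_2(\mathbb Z);H^1(U_1;\mathrm{Pol}_k))$, and this subspace restricts to zero on $U_1$. It suffices to show that the image contains this subspace, and also a class that is non-zero on $U_1$. We may extend scalars to $\mathbb C$.

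*Step 1: Cuspidal classes.* We use the main theorem on rank-one Eisenstein cohomology of Harder and Raghuram [HR], for $GL_2\times GL_1\subset GL_3$. Let $f$ be a cuspidal eigenform of weight $k+3$. The $f$-isotypic part of the boundary cohomology in degree two is the sum of a line for $\Gamma_1$ and a line for $\Gamma_2$. The theorem says that the image of $H^2(\Gamma;\mathrm{Pol}_k)$ in it is the graph of the standard intertwining operator.

The archimedean factor of this operator is an isomorphism [HR]. At level one its finite factor is a ratio of consecutive critical values of $L(f,s)$. As the infinitesimal character is $(k+1,0,-1)$ up to twist and duality, this ratio is
$$L(f,k+1)/L(f,k+2).$$
Both points lie in the region of absolute convergence of the Euler product, so the ratio is finite and non-zero. The graph therefore projects onto the line for $\Gamma_1$.

*Step 2: The remaining class.* This amounts to the absence of ghost classes. That is left open in [BHHM], with the remark that Harder has outlined a transcendental argument. We use a series of the kind studied by Nori [No].

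On the space of inner products $q$ of volume one on $\mathbb R^3$, define for $v\ne0$
$$\xi_v=\frac{q(v,-)}{q(v,v)},\qquad\omega_v=\xi_v^{\,k}\,\det(\xi_v,d\xi_v,d\xi_v).$$
This is a $2$-form with values in $\mathrm{Pol}_k\otimes\mathbb R$. It is closed, because it is pulled back from the affine plane $\{\xi:\xi(v)=1\}$. By equivariance and homogeneity, its norm at $q$ is a constant times $q(v,v)^{-(k+3)/2}$. So $\omega=\sum_{v\in\mathbb Z^3\setminus0}\omega_v$ converges to a closed $\Gamma$-invariant form.

Evaluate polynomials at the $U_1$-fixed vector $e_1$, and integrate $\omega$ over the torus
$$U_1\backslash U_1(\mathbb R)\cdot\mathrm{diag}(t^4,t^{-2},t^{-2}).$$
The result is independent of $t$. The terms $v=ne_1$ contribute $\pm4\zeta(k+3)$. The torus has area $O(t^6)$ and the evaluation has norm $O(t^{2k})$, while $\sum_{v\notin\mathbb Ze_1}q(v,v)^{-(k+3)/2}$ stays bounded as $t\to0$. So the other terms tend to zero, and the period is non-zero. ∎

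### 7.3. The connecting map

**Proposition 7.2.** *The map $\delta$ restricts to an isomorphism on the part of weight $k=2j-1$.*

*Proof.* The dimensions agree, so it suffices to prove surjectivity. A class in $H_{4j}(\partial)$ that vanishes in $BD$ is the boundary of a relative class. On such a relative class, the component of $\delta$ in $\tilde H_{4j}(\partial^\flat)$ is induced by $\partial\to\partial^\flat$. When this component vanishes, $\delta$ is given up to sign by the attaching map
$$C(\partial)\to[\mathcal S_0]\amalg_{[\mathcal F_0]}[\mathcal T_0]\to\mathbb G_0 .$$
By Lemma 7.1, any class of weight $k$ in $H_{4j}(\partial)$ can be made to vanish in $BD$ by subtracting a class from $BD_1$.

*Step 1: Classes from $BD_1$ vanish in $\partial^\flat$ and in $\mathbb G_0$.* The first claim is clear. For the second, (2.1) shows that $H^{4j}[\mathcal S_0]$ has the basis $\int e^a c^b$ with $a+b=2j+1$. Here $e$ and $c$ are the twisted Euler classes of the base surface and of the circle bundle.

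Over $BD_1$ the class $e$ comes from $H^2(GL_2(\mathbb Z);\det)=0$. So the image of $H_{4j}(BD_1)$ in $H_{4j}[\mathcal S_0]$ is detected by $\int c^{2j+1}$.

Consider the subgroup $S^1\times U_1\subset D_0$, where $S^1$ rotates the fibres. Over it we have $c=x+u_1\theta_1+u_2\theta_2$. Here $x$ generates $H^2(BS^1)$, the $u_i$ are a basis of $H^1(U_1)$, and the $\theta_i$ are a basis of $H^1$ of the base torus. Thus $\int c^{2j+1}$ is a non-zero multiple of $x^{2j-1}u_1u_2$.

The image of $H_{4j}(BD_1)$ therefore comes from $[\mathcal F_0]$. It vanishes in $\mathbb G_0$ by Proposition 6.1.

*Step 2: The image of $\delta$ surjects onto $\tilde H_{4j}(\partial^\flat)$.* The map $(D_2,D_0)\to(D_2^\flat,D_0^\flat)$ has a section. So the generator lifts to a class of weight $k$ in $H_{4j}(BD_2,BD_0)$. The image of its boundary in $BD_1$ lies in $H_1(\Gamma_1;\mathrm{Pol}_k^*)=0$. It therefore comes from $H_{4j}(\partial)$. Now correct this class by a class from $BD_1$.

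*Step 3: The image of $\delta$ contains $H_{4j}(\mathbb G_0)$.* Consider the subgroup
$$D_2'=(T^2\times U_2)\rtimes GL_2(\mathbb Z)\subset D_2,$$
which does not rotate the base circle. Its map to $D_2^\flat$ factors through the acyclic group $GL_2(\mathbb Z)$. So its reduced homology vanishes in $\partial^\flat$.

By (2.1) we have $H^{4j}[\mathcal T_0]=H^1(GL_2(\mathbb Z);\mathrm{Sym}^{2j}\otimes\det)$. The map from this group to $H^{4j}(BD_2')$ is integration over the base circle. On coefficients it sends a polynomial $g(x,y)\in H^{4j}(BT^2)$ to
$$u_1\,\partial_xg+u_2\,\partial_yg\in H^1(U_2)\otimes H^{2k}(BT^2).$$
This is a split injection of $GL_2(\mathbb Z)$-modules.

Dually, the weight $k$ part of $H_{4j}(BD_2')$ surjects onto $H_{4j}[\mathcal T_0]$. This in turn surjects onto $H_{4j}(\mathbb G_0)$, because $H_{4j-1}[\mathcal F_0]=0$. Again correct by classes from $BD_1$, which by Step 1 changes nothing in $\partial^\flat$ or $\mathbb G_0$.

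By (7.1), Steps 2 and 3 prove surjectivity. ∎

*Proof of Theorem 1.1.* By Proposition 7.2, the homology of $E$ has dimension $s_{2j+2}$ in degree $4j+2$, dimension one in degree $5$, and is zero otherwise. The homology of $[\mathcal C]$ lies in the degrees $4j+1$. So the map $E\to[\mathcal C]$ can be non-zero on homology only in degree $5$.

Reversing the orientation of all three-manifolds is an involution of the whole construction. On $C(BD,\partial)$ it is induced by $-1\in GL_3(\mathbb Z)$, so it acts on weight $k$ by $(-1)^k$. By Proposition 7.2 it then acts on $H_4(E')$ by $-1$. Hence $H_5(E)$ is the class of weight zero, and it is fixed. On $H_5[\mathcal C]$ the involution acts by $-1$, since it changes the sign of $\int p_1^2$.

So $E\to[\mathcal C]$ is zero on homology, and we obtain short exact sequences
$$0\to\pi_n(B\mathcal C)\otimes\mathbb Q\to\pi_n(Bh\mathcal C)\otimes\mathbb Q\to H_{n-2}(E)\to0 .$$
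The left-hand term is $\mathbb Q$ for $n\equiv2\pmod4$ and zero otherwise. The right-hand term has dimension $s_{n/2}$ for $n\equiv0\pmod4$, dimension one for $n=7$, and is zero otherwise. ∎

## 8. Invertible TFTs

An invertible TFT on $\mathcal X$ with values in a Picard ∞-groupoid $\mathcal P$ is an infinite loop map $B\mathcal X\to\mathcal P$. A Picard ∞-groupoid with rational homotopy groups is a product of spaces $K(A,n)$, so it is enough to consider these.

**Corollary 8.1.** *Let $A$ be a rational vector space. The equivalence classes of invertible TFTs on $h\mathcal C_3$ with values in $K(A,n)$ form the group $A^{r}$, where $r$ is the dimension given in Theorem 1.1.*

*For $n\equiv2\pmod4$, every such theory on $\mathcal C_3$ descends to $h\mathcal C_3$, uniquely up to equivalence. For $n\equiv0\pmod4$ and for $n=7$, every such theory on $h\mathcal C_3$ becomes trivial on $\mathcal C_3$.*

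*Proof.* The group of equivalence classes is $\mathrm{Hom}(\pi_n(B\mathcal X)\otimes\mathbb Q,A)$. ∎

The theory with $n=2$ is the signature anomaly. The theories indexed by cusp forms exist only on the discrete category, as does the one with $n=7$, which comes from the fundamental class of the locally symmetric space of $SL_3(\mathbb Z)$.

## Appendix A. Rigid categories

The statements here are formal consequences of [Lu]. We record them in the form in which they are used. An *algebra* on $\mathcal X$ is a lax symmetric monoidal functor from $\mathcal X$ to spaces.

**Proposition A.1.** *Let $R$ be an algebra on a rigid category $\mathcal X$. There is an essentially surjective functor $\mathcal X\to\mathcal X_R$ with $\mathcal X_R(x,y)=R(x^\vee\otimes y)$ and the following property. Extensions of a functor $f\colon\mathcal X\to\mathcal Y$ to $\mathcal X_R$ correspond to maps of algebras $R\to\mathcal Y(1,f-)$.*

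*If $f$ is essentially surjective and $R=\mathcal Y(1,f-)$, then $\mathcal X_R\simeq\mathcal Y$.*

*Proof.* Give $\mathcal P=\mathrm{Fun}(\mathcal X,\mathrm{Spaces})$ the Day convolution, so that $R$ is a commutative algebra in $\mathcal P$. Let $\mathcal X_R^{op}\subset\mathrm{Mod}_R(\mathcal P)$ consist of the free modules on corepresentable functors. These are dualisable, which gives the formula for the morphism spaces. They generate, and mapping out of them preserves colimits, so $\mathrm{Mod}_R(\mathcal P)\simeq\mathrm{Fun}(\mathcal X_R,\mathrm{Spaces})$.

By [Lu, Corollary 4.8.5.21], the functor $R\mapsto\mathrm{Mod}_R(\mathcal P)$ has a right adjoint. This sends a presentably symmetric monoidal category under $\mathcal P$ to the image of its unit in $\mathcal P$. Apply the adjunction to $\mathrm{Fun}(\mathcal Y,\mathrm{Spaces})$.

In the last statement, the functor $\mathcal X_R\to\mathcal Y$ is essentially surjective, and it is fully faithful by duality. ∎

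**Corollary A.2.** *(a) Let $\mathcal Y\leftarrow\mathcal X\xrightarrow{g}\mathcal X'$ be functors of rigid categories, the first essentially surjective. Their pushout $\mathcal Q$ has the objects of $\mathcal X'$, and*
$$\mathcal Q(gx,x')\simeq\int^{a\in\mathcal X}\mathcal Y(x,a)\times\mathcal X'(ga,x').$$
*Moreover $[\mathcal Q]$ is the pushout of $[\mathcal Y]\leftarrow[\mathcal X]\to[\mathcal X']$.*

*(b) For $g\colon\mathcal O\to\mathcal X$ with $\mathcal X$ rigid, put $\mathcal X/\!/\mathcal O=\mathcal X_{g_!(*)}$. Extensions of $f\colon\mathcal X\to\mathcal Y$ to it correspond to monoidal natural transformations $*\to\mathcal Y(1,fg-)$. There is a cofibre sequence $[\mathcal O]\to[\mathcal X]\to[\mathcal X/\!/\mathcal O]$.*

*(c) An essentially surjective functor of rigid categories that is a homology equivalence on morphism spaces induces an equivalence on $[-]$.*

*Proof.* Left Kan extension $g_!$ is left adjoint to restriction, also on algebras.

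For (a), write $\mathcal Y=\mathcal X_R$. Then $\mathcal X'_{g_!R}$ has the universal property of the pushout, and duality gives the formula. The classifying space functor is left adjoint to the inclusion of Picard ∞-groupoids, so it preserves pushouts.

For (b), the first claim is Proposition A.1. When $\mathcal Y$ is a Picard ∞-groupoid, such a transformation is a null-homotopy of $fg$, and this gives the cofibre sequence.

For (c), the bar construction shows that the functor is a homology equivalence on classifying spaces. These are infinite loop spaces, so it is a rational equivalence. ∎

Adjoining a generator is the case of (b) in which $\mathcal O$ is the free symmetric monoidal ∞-groupoid on $BG$. Reduction is the case in which $\mathcal O$ has one object, whose endomorphisms are the disjoint unions of the closed morphisms to be deleted.

## References

[A] M. Atiyah, *Topological quantum field theories*, Publ. Math. IHÉS 68 (1988), 175–186.

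[BBS1] R. Boyd, C. Bregman and J. Steinebrunner, *Moduli spaces of 3-manifolds with boundary are finite*, arXiv:2404.12748.

[BBS2] R. Boyd, C. Bregman and J. Steinebrunner, *The prime decomposition fibre sequence for moduli spaces of reducible 3-manifolds*, arXiv:2604.02099.

[BHHM] J. Bajpai, G. Harder, I. Horozov and M. Moya Giusti, *Boundary and Eisenstein cohomology of $SL_3(\mathbb Z)$*, Math. Ann. 377 (2020); arXiv:1812.03734.

[BK] R. Bamler and B. Kleiner, *Ricci flow and diffeomorphism groups of 3-manifolds*, J. Amer. Math. Soc. 36 (2023); *Ricci flow and contractibility of spaces of metrics*, arXiv:1909.08710; *Diffeomorphism groups of prime 3-manifolds*, J. Reine Angew. Math. 806 (2024).

[CG] J. Cheeger and M. Gromov, *Collapsing Riemannian manifolds while keeping their curvature bounded I*, J. Differential Geom. 23 (1986).

[Ga] D. Gabai, *The Smale conjecture for hyperbolic 3-manifolds*, J. Differential Geom. 58 (2001).

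[GMTW] S. Galatius, I. Madsen, U. Tillmann and M. Weiss, *The homotopy type of the cobordism category*, Acta Math. 202 (2009), 195–239.

[Ha1] A. Hatcher, *Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds*, Topology 15 (1976).

[Ha2] A. Hatcher, *On the diffeomorphism group of $S^1\times S^2$*, Proc. Amer. Math. Soc. 83 (1981).

[Ha3] A. Hatcher, *A proof of the Smale conjecture*, Ann. of Math. 117 (1983).

[Ha4] A. Hatcher, *Spaces of incompressible surfaces*, arXiv:math/9906074.

[Ha5] A. Hatcher, *Notes on basic 3-manifold topology*.

[HKMR] S. Hong, J. Kalliongis, D. McCullough and J. H. Rubinstein, *Diffeomorphisms of elliptic 3-manifolds*, Lecture Notes in Math. 2055, Springer, 2012.

[HR] G. Harder and A. Raghuram, *Eisenstein cohomology for $GL_N$ and the special values of Rankin–Selberg $L$-functions*, Ann. of Math. Studies 203, 2020; arXiv:1405.6513.

[Iv] N. V. Ivanov, *Groups of diffeomorphisms of Waldhausen manifolds*, Zap. Nauchn. Sem. LOMI 66 (1976).

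[JT] R. Juer and U. Tillmann, *Localisations of cobordism categories and invertible TFTs in dimension two*, Homology Homotopy Appl. 15 (2013).

[Ju] A. Juhász, *Defining and classifying TQFTs via surgery*, Quantum Topol. 9 (2018).

[Lu] J. Lurie, *Higher Algebra*, 2017.

[Ma] A. Marden, *The geometry of finitely generated Kleinian groups*, Ann. of Math. 99 (1974).

[MS] D. McCullough and T. Soma, *The Smale conjecture for Seifert fibered spaces with hyperbolic base orbifold*, J. Differential Geom. 93 (2013).

[Ng] H. K. Nguyen, *On the infinite loop space structure of the cobordism category*, Algebr. Geom. Topol. 17 (2017).

[No] M. Nori, *Some Eisenstein cohomology classes for the integral unimodular group*, Proc. ICM Zürich 1994.

[Or] P. Orlik, *Seifert manifolds*, Lecture Notes in Math. 291, Springer, 1972.

[Sc] P. Scott, *The geometries of 3-manifolds*, Bull. London Math. Soc. 15 (1983).

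[So] T. Soma, *The Gromov invariant of links*, Invent. Math. 64 (1981).

[St1] J. Steinebrunner, *The classifying space of the one-dimensional bordism category and a cobordism model for TC of spaces*, arXiv:2004.14902.

[St2] J. Steinebrunner, *The surface category and tropical curves*, arXiv:2111.14757.

[St3] J. Steinebrunner, *2-dimensional TFTs via modular ∞-operads*, arXiv:2506.22104.

[Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes, 1979.

[Ti] U. Tillmann, *The classifying space of the 1+1 dimensional cobordism category*, J. Reine Angew. Math. 479 (1996), 67–75.

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
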